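\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bY}{\mathbf Y}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Leopoldt's conjecture at infinitely many primes]{Number fields which are $p$-rational and satisfy Leopoldt's conjecture at infinitely many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\abstractname{Summary}
\begin{abstract}
We prove that almost all fields in a one-parameter family with a full system of parametric units are $p$-rational for a set of primes $p$ of upper density close to $1$. As a consequence, in every degree $d\ge3$ there are totally real $S_d$-fields which satisfy Leopoldt's conjecture at infinitely many primes.
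\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field with $r_1$ real and $r_2$ complex places, and let $p$ be an odd prime. Write $\mathfrak X_p(K)$ for the Galois group of the maximal abelian pro-$p$ extension of $K$ which is unramified outside $p$. Leopoldt's conjecture asserts that this $\Z_p$-module has rank $r_2+1$. The classical result is due to Ax and Brumer \cite{Ax,Bru}:

\smallskip
{\it Abelian extensions of $\Q$ and of imaginary quadratic fields satisfy Leopoldt's conjecture at every prime.}
\smallskip

The conjecture is also known for certain further totally imaginary fields (see the survey in \cite[Sec.~1]{FJ}). Other results treat finitely many primes at a time. Buchmann and Sands \cite{BS} proved it, for a prescribed prime $p\ne5$, in infinite families of quintic fields. Ferri and Johnston \cite{FJ} proved it, for a prescribed finite set of primes, in an infinite family of totally real $S_3$-fields.

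The field $K$ is called {\it $p$-rational\/} if the stronger statement $\mathfrak X_p(K)\cong\Z_p^{r_2+1}$ holds \cite{MN}. Gras \cite[Conj.~8.11]{Gras} conjectured that every number field is $p$-rational for all large $p$. B\"ockle, Guiraud, Kalyanswamy and Khare \cite{BGKK} asked whether this is true at least for a set of primes of density one. As soon as $K$ has a unit of infinite order, finding infinitely many such primes is already a problem of Wieferich type. Maire and Rougnant \cite{MR} solved it for real quadratic fields and imaginary $S_3$-fields, assuming the generalized $abc$ conjecture. Very recently, a determinant method of Matsusaka \cite{Mat} led to unconditional proofs that there are infinitely many non-Wieferich primes to base $2$ (Bachmann \cite{Bac}; see \cite{Oga} for their density) and infinitely many non-Wall--Sun--Sun primes (Nishibuchi \cite{Nis}). The latter result says that $\Q(\sqrt5)$ is $p$-rational for infinitely many $p$. To our knowledge, no field of unit rank at least $2$ was known to have this property, and no non-abelian totally real field was known to satisfy Leopoldt's conjecture at infinitely many primes.

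We show that such fields exist in abundance. Let $F(T,X)\in\Z[T,X]$ be irreducible over $\C$, and monic of degree $d\ge2$ in $X$. Let $\theta$ be the class of $X$ in $\mathcal K=\Q(T)[X]/(F)$. We call $u\in\mathcal K^\times$ a {\it parametric unit\/} if $u$ and $u^{-1}$ are integral over $\Z[T]$. For $t\in\Z$ we put $K_t=\Q[X]/(F(t,X))$. Densities of sets of primes are natural densities among all primes.

\begin{thm}\label{thm:family}
Suppose that $\mathcal K$ contains $r\ge1$ multiplicatively independent parametric units $u_1,\dots,u_r$, and put $A=6rd+2$. There is a constant $C$ such that the following holds for all $B\ge3$ and $0<\varepsilon\le1$. Consider the integers $t$ with $|t|\le B$ for which $K_t$ is a field of unit rank $r$. With at most
\begin{equation}\label{eq:exceptions}
C\,B^{2/3}\left(\frac{\log B}{\varepsilon}\right)^{A}
\end{equation}
exceptions, $K_t$ is $p$-rational for a set of primes $p$ of upper density greater than $1-\varepsilon$.
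\end{thm}

\begin{thm}\label{thm:signature}
Let $r_1,r_2$ be nonnegative integers with $r_1+r_2\ge2$, let $d=r_1+2r_2$, and let $\varepsilon>0$. There are infinitely many number fields of signature $(r_1,r_2)$, whose normal closure has Galois group $S_d$, and each of which is $p$-rational for a set of primes $p$ of upper density greater than $1-\varepsilon$.
\end{thm}

Theorem~\ref{thm:family} applies, for example, to the real quadratic fields, Ennola's cubic fields and Shanks' simplest cubic fields, given by
$$
X^2-TX-1,\qquad X(X-1)(X+T)-1,\qquad X^3-TX^2-(T+3)X-1.
$$
The parametric units are $\theta$ in the first case, $\theta,\theta-1$ in the second, and $\theta,\theta+1$ in the third. The choice $\varepsilon=B^{-1/(6A)}$ shows that, for almost all members $K_t$ of these families, the upper density is greater than $1-|t|^{-1/(6A)}$.

The totally real cubic case of Theorem~\ref{thm:signature} also provides non-abelian {\it Galois\/} examples.

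\begin{cor}\label{cor:S3}
Let $\varepsilon>0$. There are infinitely many totally real Galois extensions of $\Q$ with group $S_3$, each of which satisfies Leopoldt's conjecture at a set of primes of upper density greater than $1-\varepsilon$.
\end{cor}

We stress that the proof bounds the number of exceptional $t$ without locating them. It therefore does not decide the question for any prescribed field. Nor does it give a positive lower density.

In Section~2 we derive the three statements from an estimate for triples of parameters, Lemma~\ref{lem:main}. This estimate is the heart of the matter, and Section~3 is devoted to its proof.

\section{Proofs of the results}

{\sc Proof of Theorem~\ref{thm:family}}.
The argument is divided into four steps. Unless we say otherwise, implied constants depend only on $F$ and $u_1,\dots,u_r$.

\smallskip
{\it Step~1. From $p$-rationality to Fermat quotients}.
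Choose a nonzero multiple $q(T)\in\Z[T]$ of the discriminant of $F$ such that all $u_i^{\pm1}$ lie in
$$R=\Z[T,1/q][\theta].$$
Then $q/F_X(T,\theta)\in\Z[T,\theta]$, so $R$ is stable under $d/dT$, which we denote by a prime. In Step~2 we shall replace $q$ by a multiple. This excludes finitely many $t$, and finitely many $p$ for every other $t$, and is therefore harmless.

Let $t\in\Z$ and $p\nmid 2q(t)$. The ring $\mathcal O=\Z_p[X]/(F(t,X))$ is a product of rings of integers of unramified extensions of $\Q_p$. Let $\sigma$ be its Frobenius automorphism. The {\it Fermat quotient}
$$
\ell(v)=\frac{v^p-\sigma v}{p\,v^p}\bmod p
$$
is a homomorphism from $\mathcal O^\times$ to the additive group $\mathcal O/p\mathcal O$. We say that $t$ is {\it singular at $p$} if $p\nmid2q(t)$ and $\ell(u_1(t)),\dots,\ell(u_r(t))$ are linearly dependent over $\F_p$. We have the following standard criterion (cf.\ \cite[Sec.~4]{BGKK}):

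\smallskip
{\it Let $K_t$ be a field of unit rank $r$, and suppose that $p$ divides neither $2q(t)$ nor the class number of $K_t$. If $t$ is not singular at $p$, then $K_t$ is $p$-rational.}
\smallskip

Indeed, since $p$ is odd and unramified, the pro-$p$ completions $E$ of the global unit group and $U$ of $\mathcal O^\times$ are free over $\Z_p$, of ranks $r$ and $d$. The $u_i(t)$ are global units, and $\ell$ factors through $U/U^p$. Hence $E/E^p\to U/U^p$ is injective, and the cokernel of $E\to U$ is free of rank $d-r=r_2+1$. By class field theory, this cokernel is $\mathfrak X_p(K_t)$.

By the prime number theorem, the lower density of the primes at which $t$ is singular equals
$$
\delta(t)=\liminf_{x\to\infty}\frac1x\sum_{\substack{p\le x\\ t\text{ singular at }p}}\log p .
$$
Thus it suffices to show that the size of the set
$$\mathcal E=\{t\in\Z:\ |t|\le B,\ q(t)\ne0,\ \delta(t)\ge\varepsilon\}$$
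is bounded by \eqref{eq:exceptions}.

\smallskip
{\it Step~2. From units to power series}.
If $q(t)\ne0$, Hensel's lemma gives an expansion map $R\to K_t[[z]]$, $f\mapsto f(t+z)$, which sends $T$ to $t+z$. For $1\le i\le r$ and $0\le j<d$ we define
\begin{equation}\label{eq:ydef}
\lambda_{i,t}(z)=\log\frac{u_i(t+z)}{u_i(t)},\qquad
y_{ij,t}(z)=\Tr\big(\theta(t+z)^j\lambda_{i,t}(z)\big)\in z\Q[[z]].
\end{equation}
These series satisfy linear relations, so we select a basis, in a way which does not depend on $t$.

Let $\Omega$ be a splitting field of $F$ over $\Q(T)$, let $\theta_1,\dots,\theta_d\in\Omega$ be the roots, and let $u_{il}$ be the image of $u_i$ under $\theta\mapsto\theta_l$. Let $V$ be the span of the classes $[u_{il}]$ in $(\Omega^\times/\text{constants})\otimes\Q$, and put $\nu=\dim V\le rd$. The elements
$$
Y_{ij}=\sum_{l=1}^d\theta_l^{\,j}\otimes[u_{il}]\in\Omega\otimes_\Q V
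$$
are invariant under $\Gal(\Omega/\Q(T))$. They span $\Omega\otimes V$ over $\Omega$, because the Vandermonde matrix is invertible. Choose a basis $Y_1,\dots,Y_\nu$ among them. By invariance,
\begin{equation}\label{eq:basis}
Y_{ij}=\sum_{b=1}^\nu c_{ijb}(T)\,Y_b\qquad\text{with }c_{ijb}\in\Q(T).
\end{equation}

We claim that the $r\times d$ matrix of the linear forms \eqref{eq:basis}, with the $Y_b$ regarded as indeterminates, has rank $r$. Fix a place $\mathfrak P$ of $\Omega$ above $T=\infty$. The linear form $\ord_{\mathfrak P}$ on $V$ specializes our matrix to the product of $(\ord_{\mathfrak P}u_{il})$ and the Vandermonde matrix. If $(\ord_{\mathfrak P}u_{il})$ had rank less than $r$, some nontrivial product of powers of the $u_i$ would have no zero or pole above $\infty$. Being a parametric unit, it would have none at all. As $F$ is irreducible over $\C$, it would be a rational number, and hence $\pm1$. This contradicts the independence of the $u_i$, and proves the claim.

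Fix a nonzero $r\times r$ minor $\Phi$ of this matrix. It is a form of degree $r$ in $Y_1,\dots,Y_\nu$. After subtracting suitable integer multiples of $Y_1$ from the other basis elements, we may assume that $Y_1^r$ occurs in $\Phi$. We now enlarge $q$ so that all $c_{ijb}$ lie in $\Z[T,1/q]$, and so that the coefficient of $Y_1^r$ in $\Phi$ is a unit of this ring.

For $q(t)\ne0$, embed $\Omega$ in $\C((z))$ with $T\mapsto t+z$. The $\Omega$-linear map $f\otimes[v]\mapsto f\log(v/v|_{z=0})$ sends $Y_{ij}$ to $y_{ij,t}$. Let $y_{b,t}$ be the image of $Y_b$. It is a fixed integer linear combination of the $y_{ij,t}$, and
\begin{equation}\label{eq:ybasis}
y_{ij,t}(z)=\sum_{b=1}^\nu c_{ijb}(t+z)\,y_{b,t}(z).
\end{equation}
Both $(\theta^j)'$ and $u_i'/u_i$ lie in $R$. So, differentiating \eqref{eq:ydef}, we find that the vector $y_t=(y_{b,t})_b$ satisfies
\begin{equation}\label{eq:ode}
\frac{dy_t}{dz}=M(t+z)\,y_t+\beta(t+z),
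\end{equation}
where the matrix $M$ and the vector $\beta$ have entries in $\Z[T,1/q]$ and do not depend on $t$.

\smallskip
{\it Step~3. Triples of parameters}.
Call $h=(h_1,h_2,h_3)\in\Z^3$ {\it admissible\/} if the three polynomials $q(T+h_a)$, $a=1,2,3$, have pairwise disjoint sets of complex roots. Put
$$q_h(T)=q(T+h_1)\,q(T+h_2)\,q(T+h_3).$$

\begin{lem}\label{lem:indep}
If $h$ is admissible and $q_h(t)\ne0$, then the $3\nu$ series $y_{b,t+h_a}(z)$ are algebraically independent over $\C(z)$.
\end{lem}

\begin{proof}
Let $\Omega_a\subset\C((z))$ be the splitting field of $F(t+h_a+z,X)$ over $\C(z)$, and let $\Omega_*$ be the compositum of the three fields. Choose $\nu$ of the $u_{il}$ whose classes form a basis of $V$, and let $v_{a1},\dots,v_{a\nu}$ be their images in $\Omega_a$. Our series arise from the series $\log(v_{ab}/v_{ab}(0))$ by an invertible linear transformation over $\Omega_*$.

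We use Ostrowski's theorem \cite{Kol}: if elements of $\C((z))$ with derivatives in a differential subfield $\Omega_*\supset\C$ are algebraically dependent over $\Omega_*$, then a nontrivial $\C$-linear combination of them lies in $\Omega_*$. So, if the lemma fails, some differential $\sum\gamma_{ab}\,dv_{ab}/v_{ab}$, with $\gamma_{ab}\in\C$ not all zero, is exact. Taking residues, we get
$$
D_1+D_2+D_3=0,\qquad\text{where } D_a=\sum_b\gamma_{ab}\dv(v_{ab}).
$$
The group $\Gal(\Omega_*/\C(z))$ is generated by the inertia groups at finite places. By admissibility, each of these acts trivially on at least two of the $\Omega_a$. It therefore fixes two of the $D_a$, and so all three. Consequently $D_a$ is the average of its conjugates, that is, a linear combination of the divisors of the norms of the $v_{ab}$ to $\C(z)$. These norms are units of $\C[z]$, whence $D_a=0$. But the divisors of $v_{a1},\dots,v_{a\nu}$ are linearly independent over $\Q$, and hence over $\C$. This is a contradiction.
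\end{proof}

With the help of Lemma~\ref{lem:indep} we shall prove in Section~3 that, for most primes, only a few translates of an admissible triple consist of singular parameters.

\begin{lem}\label{lem:main}
Let $B\ge3$, and let $h$ be admissible with all $|h_a|\le B$. Let $S$ be a set of integers $t$ with $|t|\le B$ and $q_h(t)\ne0$. Denote by $S_p$ the set of $t\in S$ for which $t+h_1$, $t+h_2$, $t+h_3$ are all singular at $p$. Then
$$
\limsup_{x\to\infty}\frac1x\sum_{p\le x}|S_p|\log p\ \ll\ |S|^{1-1/A}\log B .
$$
The implied constant does not depend on $B$, $h$ or $S$.
\end{lem}

\smallskip
{\it Step~4. Counting the exceptions}.
Let $\mathcal E_p$ be the set of elements of $\mathcal E$ which are singular at $p$. The definition of $\mathcal E$, H\"older's inequality and the prime number theorem give
$$
\liminf_{x\to\infty}\frac1x\sum_{p\le x}|\mathcal E_p|^3\log p\ \ge\ \varepsilon^3|\mathcal E|^3 .
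$$
Write the triples in $\mathcal E^3$ as $(t,t+h_2,t+h_3)$, and put $h=(0,h_2,h_3)$. Only $O(|\mathcal E|^2)$ of them have a non-admissible $h$, since in that case the difference of two entries is a difference of two roots of $q$. For admissible $h$, let $S(h)$ be the set of $t$ which occur. There are $O(B^2)$ values of $h$, and $\sum_h|S(h)|\le|\mathcal E|^3$. By Lemma~\ref{lem:main}, with $2B$ in place of $B$, and by H\"older's inequality,
$$
\varepsilon^3|\mathcal E|^3\ll|\mathcal E|^2+\log B\sum_h|S(h)|^{1-1/A}
\ll|\mathcal E|^2+B^{2/A}|\mathcal E|^{3-3/A}\log B .
$$
Hence $|\mathcal E|\ll\varepsilon^{-3}$ or $|\mathcal E|\ll B^{2/3}\varepsilon^{-A}(\log B)^{A/3}$. Either bound implies \eqref{eq:exceptions}.
\hfill\qed

\bigskip
{\sc Proof of Theorem~\ref{thm:signature}}.
We use a family of the type introduced by Ankeny, Brauer and Chowla \cite{ABC} (see also \cite{HK}). Put $r=r_1+r_2-1$. Let $v(X)=X$ if $r_1\ge1$, and $v(X)=X^2$ if $r_1=0$. For a large integer $H$ and $1\le i\le r$ define
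$$
P_i(X)=\begin{cases}X-iH&\text{if }i<r_1,\\ (X-iH)^2+H^2&\text{if }i\ge r_1,\end{cases}
$$
and let
$$
F(T,X)=(v(X)+T)\,P_1(X)\cdots P_r(X)-1 .
$$
This polynomial is monic of degree $d$ in $X$. It is irreducible over $\C$, being linear in $T$ with coprime coefficients. The elements $u_i=P_i(\theta)$ are parametric units. They are independent, because $\theta$ is transcendental and the $P_i$ are pairwise coprime. As $t\to+\infty$, all but $\deg v$ roots of $F(t,X)$ tend to the simple roots of $P_1\cdots P_r$, and the others are asymptotic to the roots of $v(X)+t$. So $F(t,X)$ has exactly $r_1$ real roots for large $t$.

Next we show that $F$ has Galois group $S_d$ over $\C(T)$. Let $g$ be the polynomial $P_1\cdots P_r$ for $H=1$, and put $s=H^{-d/2}$. After rescaling $X$ and $T$, the group in question is the monodromy group of the rational function $s^2/g-v$, of degree $d$. The roots of $s^2g'+v'g^2$ are critical points of this function. Near a root $\alpha$ of $g$ there are two of them, namely $\alpha\pm s\xi+O(s^2)$, where $\xi^2=-1/(v'(\alpha)g'(\alpha))$. Their critical values are
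$$-v(\alpha)\mp2s\,v'(\alpha)\,\xi+O(s^2).$$
If $v=X^2$, there is in addition a critical value $O(s^2)$, and the critical value $\infty$. The numbers $v(\alpha)$ are distinct and nonzero, as all $\alpha$ have positive real part. Thus, for large $H$, there are $2d-2$ distinct critical values. By the Riemann--Hurwitz formula, every local monodromy is then a transposition. A transitive group generated by transpositions is $S_d$.

By Hilbert's irreducibility theorem \cite[Ch.~9]{Ser}, the polynomial $F(t,X)$ has Galois group $S_d$ over $\Q$ for a set of positive integers $t$ of density one. By Theorem~\ref{thm:family}, the fields $K_t$ have all the required properties for $t$ in a set of density one. Hilbert's theorem, applied over a fixed number field, shows that each field occurs only for a set of $t$ of density zero. So we obtain infinitely many fields.
\hfill\qed

\bigskip
{\sc Proof of Corollary~\ref{cor:S3}}.
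Take the normal closures of the fields in Theorem~\ref{thm:signature} for $(r_1,r_2)=(3,0)$. As observed in \cite{FJ}, Leopoldt's conjecture passes from a cubic field to its normal closure. Indeed, the kernel of the Leopoldt map, tensored with $\Q_p$, is a $\Q_p[S_3]$-module, and its invariants under a subgroup form the corresponding kernel for the fixed field. This kernel is zero for the cubic field by assumption, and for the quadratic field trivially. But every irreducible representation of $S_3$ has nonzero invariants under a transposition or under $A_3$.
\hfill\qed

\section{Proof of Lemma~\ref{lem:main}}

We construct a nonzero integer determinant, find prime factors of it by exhibiting a large kernel modulo $p$, and compare with its size. This is the arithmetic counterpart of the identification of factors in polynomial determinants (see \cite[Sec.~2.4]{Kra} and \cite[Sec.~3]{CFK}). The same principle is used, with explicit matrices of harmonic sums, in \cite{Mat,Bac,Nis,Oga}. Our determinant is instead an interpolation determinant in the sense of Laurent \cite{Lau}, built from jets of solutions of differential equations as in Bost's work \cite{Bos}.

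In the first step we prove that the determinant does not vanish, by a Wronskian argument in the manner of Shidlovskii \cite[Ch.~3]{Shi}. In the second step we bound its size. In the third step we show that, for $t\in S_p$, our series satisfy three algebraic equations modulo $p$, which do not depend on $t$ and which involve one auxiliary unknown. Here we use the calculus of $p$-derivations (cf.\ \cite{Bui}) and, as Heath-Brown does in \cite{HB}, the fact that a truncated logarithm of degree $O(p)$ satisfies a differential equation modulo $p$. In the fourth step we convert the resulting loss of two dimensions into factors of the determinant.

We first fix the parameters. Put $N=3\nu$. If $|S|<2^{N+1}$, the lemma is trivial. Otherwise, let
$$
m=\left\lfloor\tfrac12|S|^{1/(N+1)}\right\rfloor,\qquad \rho=\binom{m+N}{N}.
$$
Then
\begin{equation}\label{eq:param}
m\gg|S|^{1/(N+1)},\qquad \rho\gg m^N,\qquad 2m\rho\le(2m)^{N+1}\le|S| .
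\end{equation}
A further integer parameter $k$ will tend to infinity while $B$, $h$ and $S$ remain fixed. We write $O_S(1)$ for a quantity which is bounded in terms of $B$, $h$ and $S$, independently of $k$ and $p$. ``Large $k$'' means large in terms of the same data.

Let $\bY_a=(Y_{a,1},\dots,Y_{a,\nu})$, $a=1,2,3$, be indeterminates, and write $\bY=(\bY_1,\bY_2,\bY_3)$ and $\by_t=(y_{t+h_1},y_{t+h_2},y_{t+h_3})$. Let $\mathcal P$ be the set of monomials in $T$ and $\bY$ of degree less than $k$ in $T$ and of total degree at most $m$ in $\bY$. It has $\rho k$ elements. For a polynomial $P(T,\bY)$ and $t\in S$ put
$$P_t(z)=P(t+z,\by_t(z)).$$

\bigskip
{\it Step~1. A nonzero determinant}.
We claim that every nonzero $P$ in the $\Q$-span of $\mathcal P$ satisfies
\begin{equation}\label{eq:zero}
\sum_{t\in S}\ord_{z=0}P_t\le\rho k+c_0,
\end{equation}
where $c_0=O_S(1)$ does not depend on $P$.

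Let $\pi(T)$ be a power of $q_h$ which clears the denominators of all $M(T+h_a)$ and $\beta(T+h_a)$. Consider the derivation
$$
\partial=\pi(T)\Big(\frac{\partial}{\partial T}+\sum_{a=1}^3\big(M(T+h_a)\bY_a+\beta(T+h_a)\big)\cdot\nabla_{\bY_a}\Big).
$$
By \eqref{eq:ode} we have $(\partial P)_t=\pi(t+z)\,dP_t/dz$. The polynomials of degree at most $m$ in $\bY$ form a free $\Q[T]$-module $\Lambda_0$ of rank $\rho$. The derivation $\partial$ preserves $\Lambda_0$ and raises the degree in $T$ by $O(1)$.

Let $s\le\rho$ be maximal such that $P,\partial P,\dots,\partial^{s-1}P$ are linearly independent over $\Q(T)$. Their $\Q(T)$-span is stable under $\partial$. Hence so is its intersection with $\Lambda_0$, which is a free $\Q[T]$-module with a basis $e_1,\dots,e_s$. Write
$$
\partial^{j-1}P=\sum_{i=1}^s\omega_{ji}(T)\,e_i\quad(1\le j\le s),\qquad\omega=\det(\omega_{ji})\in\Q[T].
$$
The polynomial $\omega$ is nonzero, and it divides every $s\times s$ minor of the matrix of coefficients of $P,\dots,\partial^{s-1}P$. Therefore $\deg\omega\le\rho k+O(\rho^2)$.

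Now let $t\in S$. The vector $((e_1)_t,\dots,(e_s)_t)$ is not zero, by Lemma~\ref{lem:indep}. It solves a homogeneous linear differential system which is regular at $z=0$, since $\pi(t)\ne0$. So it does not vanish at $z=0$. On the other hand, each $(\partial^{j-1}P)_t$ vanishes to order at least $\ord P_t-\rho$. By Cramer's rule, $\omega$ vanishes at $T=t$ to at least this order. Summation over $t\in S$ gives \eqref{eq:zero}.

Let $n$ be the least integer with $n|S|>\rho k+c_0$. By \eqref{eq:param}, for large $k$,
\begin{equation}\label{eq:n}
\rho k\le n|S|\le\rho k+O_S(1),\qquad mn\le k .
\end{equation}
Consider the matrix with rows indexed by the pairs $(t,j)$, where $t\in S$ and $0\le j<n$, with columns indexed by the monomials $P\in\mathcal P$, and with the coefficient of $z^j$ in $P_t$ as entry. By \eqref{eq:zero}, its columns are linearly independent. We select $\rho k$ linearly independent rows. By \eqref{eq:n}, {\it only $O_S(1)$ rows are discarded}.

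\smallskip
{\it Step~2. Denominators and size}.
Let $t$ be an integer with $q(t)\ne0$, and let $\theta_t$ be the class of $X$ in $K_t$. The substitution $z=q(t)^2\zeta$, $\theta(t+z)=\theta_t+q(t)\xi$ turns the equation $F=0$ into
$$\xi=\frac{q(t)}{F_X(t,\theta_t)}\,J(\zeta,\xi),$$
where $J\in\Z[\theta_t][\zeta,\xi]$ lies in the ideal $(\zeta,\xi^2)$. The fraction belongs to $\Z[\theta_t]$, so $\xi\in\Z[\theta_t][[\zeta]]$. Also $q(t)/q(t+z)\in\Z[[\zeta]]$. Hence every $f\in R$ satisfies
$$f(t+z)\in q(t)^{-c}\,\Z[\theta_t][[z/q(t)^2]],$$
with $c$ depending only on $f$.

We apply this to $u_i'/u_i$ and to the powers of $\theta$. Put $L_j=\operatorname{lcm}(1,\dots,j)$. We obtain a constant $c_1$ such that the coefficient of $z^j$ in $y_{b,t}$, $j\ge1$, becomes an integer when multiplied by $L_j\,q(t)^{c_1j}$. Therefore row $(t,j)$ of our matrix becomes integral when multiplied by $L_n^m\,q_h(t)^{c_1j}$. Let $D$ be the determinant of the selected rows, scaled in this way. It is a nonzero integer.

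There is $c_2\in(0,1]$ such that each integer which is not a root of $q$ has distance at least $2c_2$ from all roots of $q$. On the discs $|T-t-h_a|\le c_2$, $t\in S$, the roots of $F$ are holomorphic and bounded by $B^{O(1)}$, and $|q(T)|\gg1$. So the conjugates of $u_i'/u_i$ are bounded there by $B^{O(1)}$, and the same bound holds for the components of $\by_t(z)$ on $|z|\le c_2$. We use Cauchy's inequality, together with $\log L_n\ll n$, $|q_h(t)|\le B^{O(1)}$ and \eqref{eq:n}. They show that the scaled entries have absolute value at most
$$\exp O\big((k+m+n)\log B+mn\big)=B^{O(k)}.$$
Consequently, for large $k$,
\begin{equation}\label{eq:size}
\log|D|\ll\rho k^2\log B .
\end{equation}

\smallskip
{\it Step~3. Three equations modulo $p$}.
Let $p>n$ be a prime. For large $k$, it divides none of the numbers $2q_h(t)$, $t\in S$. For $t\in\Z$ put
$$w_t(z)=\frac{(t+z)^p-z^p-t}{p}\in\Z[z],$$
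and let $\eta_i=u_i'/u_i\in R$. We claim that there are $G_1,\dots,G_r\in R/pR$ such that, for every integer $t$ with $p\nmid q(t)$,
\begin{equation}\label{eq:key}
G_i(t+z)+w_t(z)\,\eta_i(t+z)^p\equiv\ell(u_i(t))+\lambda_{i,t}(z)\pmod{p,\ z^p}.
\end{equation}
Moreover, each $G_i$ is a polynomial of degree $O(p)$ in $T$ and $\theta$, divided by $q^{O(p)}$.

The quantities $\eta_i^p$, $\ell(u_i(t))$ and $\lambda_{i,t}$ are additive in $u_i$. Since $u_i$ is a polynomial in $T,\theta$ divided by a power of $q$, it is enough to prove the claim for a fixed $v\in\Z[T,X]$ such that $v(T,\theta)$ is a unit of $R$. For $f\in\Z[T,X]$ write
$$f^\flat=\frac{f(T,X)^p-f(T^p,X^p)}{p}\in\Z[T,X].$$
With all polynomials evaluated at $X=\theta$, define
$$
G=\frac{v^\flat-(v_X/F_X)^pF^\flat}{v^p},\qquad\eta=\frac{v'}{v}=\frac{v_T-v_XF_T/F_X}{v}.
$$
Then $G$ has the asserted shape. Modulo $p$ we have
$$(f^\flat)'=f^{p-1}f'-T^{p-1}f_T^p-\theta^{p-1}\theta'f_X^p .$$
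Applying this to $f=v$ and $f=F$, we obtain $G'=\eta-T^{p-1}\eta^p$. Since $dw_t/dz=(t+z)^{p-1}-z^{p-1}$, the two sides of \eqref{eq:key} have the same derivative modulo $(p,z^{p-1})$. It remains to compare their constant terms. Put $w=w_t(0)$, so that $t=t^p-pw$, and write $\sigma\theta_t=\theta_t^p+p\xi$. Expanding $F(t,\sigma\theta_t)=0$ and $\sigma v=v(t,\sigma\theta_t)$ around $(t^p,\theta_t^p)$, we get, at the point $(t,\theta_t)$,
$$
\xi F_X^p\equiv F^\flat+wF_T^p,\qquad v^p\,\ell(v)\equiv v^\flat+wv_T^p-\xi v_X^p\pmod p .
$$
Elimination of $\xi$ gives $\ell(v)=G+w\eta^p$. This proves \eqref{eq:key}.

Next, observe that
$$
w_{t+h_a}(z)=w_t(z)+\psi_a(t+z),\qquad\text{where }\psi_a(T)=\frac{(T+h_a)^p-T^p-h_a}{p}\in\Z[T].
$$
Thus the single series $w_t$ serves for all three parameters $t+h_a$. Define elements of $\F_p(T)$ by
$$
\alpha_{aij}(T)=\Tr(\theta^j\eta_i^p)(T+h_a),\qquad
g_{aij}(T)=\Tr(\theta^jG_i)(T+h_a)+\psi_a(T)\,\alpha_{aij}(T).
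$$
Let $t\in S_p$. For each $a$ there is a nonzero $\gamma\in\F_p^r$ with $\sum_i\gamma_i\,\ell(u_i(t+h_a))=0$. We form this combination of the congruences \eqref{eq:key} at $t+h_a$, multiply by $\theta(t+h_a+z)^j$, and take the trace. For all $j$, the result is
\begin{equation}\label{eq:kernel}
\sum_{i=1}^r\gamma_i\big(y_{ij,t+h_a}(z)-g_{aij}(t+z)-w_t(z)\,\alpha_{aij}(t+z)\big)\equiv0\pmod{p,\ z^p}.
\end{equation}

Let $W$ be a new indeterminate. In the $r\times d$ matrix
$$
\Big(\sum_{b=1}^\nu c_{ijb}(T+h_a)\,Y_{a,b}-g_{aij}(T)-W\alpha_{aij}(T)\Big)_{i,j}
$$
take the minor on the same columns as $\Phi$. Its coefficient of $Y_{a,1}^r$ is a unit of $\F_p[T,1/q_h]$, by the choice of $q$. Divide by this coefficient, and call the result $\Phi_a(T,\bY_a,W)$. It has total degree $r$ in $\bY_a,W$, and is monic of degree $r$ in $Y_{a,1}$. By \eqref{eq:ybasis} and \eqref{eq:kernel},
\begin{equation}\label{eq:three}
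\Phi_a\big(t+z,\,y_{t+h_a}(z),\,w_t(z)\big)\equiv0\pmod{p,\ z^p}\qquad(t\in S_p,\ a=1,2,3).
\end{equation}

To record the degrees in $T$, let $\mathcal R_j$ be the space of $f\in\F_p(T)$ for which $q_h^{\kappa pj}f$ is a polynomial of degree at most $\kappa'pj$. Here $\kappa$ and $\kappa'\ge3\kappa\deg q$ are positive integers, so that $\mathcal R_j\subset\mathcal R_{j+1}$ and $\mathcal R_i\mathcal R_j\subset\mathcal R_{i+j}$. The trace of $\theta^j$ is a polynomial in $T$ of degree $O(j)$, and translation does not change degrees. Hence we can choose $\kappa$ and $\kappa'$, independently of $p$ and $h$, such that all coefficients of the $\Phi_a$ lie in $\mathcal R_1$.

\smallskip
{\it Step~4. Factors of $D$}.
Let $P\in\mathcal P$. Working modulo $p$, we repeatedly replace $Y_{a,1}^r$ by $Y_{a,1}^r-\Phi_a$. Such a replacement does not increase the total degree in $\bY,W$, and it lowers the total degree in $Y_{1,1},Y_{2,1},Y_{3,1}$. After at most $m$ rounds we arrive at a remainder which has degree less than $r$ in each of these three variables, and degree at most $m$ in the other $N-2$ variables, $W$ included. Its coefficients lie in the span of $T^e\mathcal R_m$, $0\le e<k$. So all the remainders lie in a single $\F_p$-vector space, of dimension at most
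\begin{equation}\label{eq:dim}
r^3(m+1)^{N-2}(k+\kappa'pm)\ \ll\ \rho\Big(\frac{k}{m^2}+\frac pm\Big).
\end{equation}

For $t\in S_p$, the series $P_t(z)$ modulo $(p,z^n)$ is obtained by substituting $(t+z,\by_t(z),w_t(z))$ for $(T,\bY,W)$ in the remainder of $P$. This follows from \eqref{eq:three}, since $n<p$. Therefore the rows $(t,j)$ with $t\in S_p$ have rank at most \eqref{eq:dim} modulo $p$. If $p\le k\sqrt m$, this rank is $O(\rho k/\sqrt m)$.

By \eqref{eq:n}, at least $\rho k|S_p|/|S|-O_S(1)$ of these rows occur in $D$. A square integer matrix of corank $\mu$ modulo $p$ has determinant divisible by $p^\mu$. Hence there is a constant $c_3$ such that, for large $k$,
$$
\ord_pD\ \ge\ \rho k\Big(\frac{|S_p|}{|S|}-\frac{c_3}{\sqrt m}\Big)\qquad\text{for all primes } n<p\le k\sqrt m .
$$
We multiply by $\log p$, sum over these primes, and compare with \eqref{eq:size}. By Chebyshev's bound $\sum_{p\le x}\log p\ll x$, this yields
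$$
\sum_{n<p\le k\sqrt m}|S_p|\log p\ \ll\ k\,|S|\log B .
$$
The primes $p\le n$ contribute only $O(n|S|)=O(k|S|)$. Given a large $x$, take $k=\lceil x/\sqrt m\rceil$. Then, by \eqref{eq:param},
$$
\limsup_{x\to\infty}\frac1x\sum_{p\le x}|S_p|\log p\ \ll\ \frac{|S|\log B}{\sqrt m}\ \ll\ |S|^{1-1/(2N+2)}\log B .
$$
Since $2N+2=6\nu+2\le A$, Lemma~\ref{lem:main} follows.
\hfill\qed

\end{document}
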